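\documentclass[12pt]{article}
\usepackage{fullpage,enumerate,amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theoi}{Theorem}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{lema}{Lemma}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\g}{\mathfrak g}
\newcommand{\cc}{\mathfrak c}
\newcommand{\A}{\mathbb A}
\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\noindent\underline{Proof}: }

\title{Periods, Plancherel measure and the refined local Gan--Gross--Prasad conjecture for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Introduction}

\medskip

Let $E/F$ be a quadratic extension of $p$-adic fields. Take hermitian spaces $V$ and $V'$ over $E$, the first of even and the second of odd dimension. Suppose that the larger is the orthogonal sum of the smaller, a line and some hyperbolic planes. To irreducible representations $\pi$ of $U(V)$ and $\pi'$ of $U(V')$, Gan, Gross and Prasad [GGP] attach a multiplicity $m(\pi,\pi')\in\{0,1\}$. When the dimensions differ by one, it counts the linear forms on $\pi\otimes\pi'$ invariant under the smaller group. When $V=0$, it counts Whittaker functionals.

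The Langlands correspondence writes each irreducible tempered representation as $\pi(\varphi,\eta)$. Here $\varphi$ is a conjugate self-dual representation of the Weil--Deligne group of $E$, and the \emph{label} $\eta$ assigns a sign to each irreducible summand $\rho$ of $\varphi$ that is conjugate self-dual of the same sign as $\varphi$. We normalize the labels as in [B3], see 2.3. Given parameters $\varphi$ for $U(V)$ and $\varphi'$ for $U(V')$, define a label for $\varphi$ by
$$\epsilon_{\varphi,\varphi'}(\rho)=\epsilon(1/2,\rho\otimes\varphi',\psi^E),$$
where $\psi^E$ is the character of $E/F$ fixed in 1.1. Define $\epsilon_{\varphi',\varphi}$ symmetrically. Put $\mu(V)=1$ or $-1$ according as $U(V)$ is quasi-split or not.

\begin{theoi}[Beuzart-Plessis]
Let $\pi$ and $\pi'$ be irreducible tempered representations of $U(V)$ and $U(V')$, with parameters $\varphi$ and $\varphi'$.
\begin{enumerate}[(i)]
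\item If $\epsilon(1/2,\varphi\otimes\varphi',\psi^E)\neq\mu(V)$, then $m(\pi,\pi')=0$.
\item If $\epsilon(1/2,\varphi\otimes\varphi',\psi^E)=\mu(V)$, then $m(\pi,\pi')=1$ when the labels of $\pi$ and $\pi'$ are $\epsilon_{\varphi,\varphi'}$ and $\epsilon_{\varphi',\varphi}$, and $m(\pi,\pi')=0$ otherwise.
\end{enumerate}
\end{theoi}

The original proof follows Waldspurger's work on orthogonal groups [W3] and has three long stages. A local relative trace formula expresses $m(\pi,\pi')$ by an integral [B1]. A second, twisted, trace formula does the same for epsilon factors [B2]. The two integrals are then compared through explicit transfer factors, Shalika germs and Weil constants [B3]. We know of no other proof over $p$-adic fields. (For real groups see [X] and [CLR].)

The proof below uses none of these three stages. It has two halves.

\begin{itemize}
\item \emph{Only the predicted pair can have $m=1$.} A pair with $m=1$ can be globalized with a nonzero period, which gives a product formula for root numbers. We globalize two local pairs with the same auxiliary data, so that the other places cancel and never have to be computed. This leaves two universal constants, which we read off in dimension at most two.

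\item \emph{Some pair has $m=1$.} We count, with the Plancherel measure, among representations of bounded level. Whittaker models show that the mass of all pairs of parameters is at most the volume of a box of pairs of characteristic polynomials. An Euler characteristic on the building shows that the mass of the pairs with $m=1$ is at least the same volume. By the first half, no pair of parameters can be missed.
\end{itemize}

The results we quote are stated in Section 2. On the multiplicity we need only three preliminary facts, which do not depend on a trace formula. Unlike [B3], we use the global part of the endoscopic classification of [Mo] and [KMSW], which is proved together with the local part. We also use the theorem of Ichino and Yamana [IY] that a nonzero period forces a nonzero central $L$-value. The converse of that theorem is not needed, and neither is the Jacquet--Rallis trace formula.

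Section 1 fixes notation and measures. The two halves of the proof occupy Sections 3 and 4, and Section 5 combines them. An appendix contains the one explicit calculation, for $U(1)\subset U(1,1)$.

Many of the ideas are borrowed. Local branching laws were deduced from global periods by Prasad [P] for triple products, and in [GGP2] for depth zero supercuspidal representations of unitary groups. These are the closest antecedents of Section 3. Our globalization lemma is a form of the Burger--Sarnak principle ([BS], [HL], [SV, \S16]), and Arthur's multiplicity formula serves as a product formula in [GI]. Lemma 4.2.1 is a version of a theorem of Meyer and Solleveld [MS]. Lemma 4.2.2 and its application to stability are modelled on [BKV]; see also [V2]. The test function of 4.5 imitates Kottwitz's Euler--Poincar\'e functions [Ko]. The orbit count in 1.2 is that of [JR]. Nelson and Venkatesh [NV] use the same geometry and measures to study branching asymptotically. The comparison in 3.2 and the exact count in 4.4--4.5 appear to be new.

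\section{Groups, measures, notation}

\subsection{Hermitian spaces and multiplicities}

Let $\omega$ be the quadratic character of $F^\times$ attached to $E$. Fix a nontrivial character $\psi$ of $F$, an element $\delta\in E^\times$ of trace zero, and $\nu\in F^\times$. Put $\psi^E(z)=\psi(\Tr_{E/F}\delta z)$. Hermitian forms $(\cdot,\cdot)$ are linear in the second variable. We write $\mathbb H$ for the hyperbolic plane and $\langle a\rangle$ for the line with form $a\bar zz'$. The space $\mathbb H^r$ has a basis $z_{\pm1},\dots,z_{\pm r}$ with $(z_i,z_j)=\delta_{i,-j}$.

Put $\mu(V)=1$ if $V$ is of the form $\mathbb H^r$ or $\mathbb H^r\oplus\langle-\nu\rangle$, and $\mu(V)=-1$ otherwise. The parity of $\dim V$ and the sign $\mu(V)$ determine the Witt class of $V$. Two spaces form a \emph{relevant pair} if their dimensions have opposite parities and their signs $\mu$ agree. Equivalently, the larger space $V$ and the smaller space $W$ satisfy
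$$V\simeq W\oplus Ez_0\oplus\mathbb H^r,\qquad (z_0,z_0)=(-1)^{\dim V}\nu.$$
Let $N$ be the unipotent radical of the stabilizer of the flag $Ez_r\subset\dots\subset Ez_r+\dots+Ez_1$, and put $\xi(u)=\psi\big(\Tr_{E/F}\sum_{i=1}^r(z_{-i},uz_{i-1})\big)$. For representations $\pi$ of $U(V)$ and $\sigma$ of $U(W)$, set
$$m(\pi,\sigma)=m(\sigma,\pi)=\dim\Hom_{U(W)N}(\pi\otimes\sigma,\xi).$$
A \emph{distinguished pair} is a pair of irreducible tempered representations, in either order, with $m\neq0$.

An odd unitary group has only one Whittaker datum. On $U(\mathbb H^r)$ we use the flag above and the character
$$u\mapsto\psi\Big(\Tr_{E/F}\sum_{i=2}^{r}(z_{-i},uz_{i-1})+\nu\delta\,(z_{-1},uz_{-1})\Big).$$
This is the datum called ``of type $\nu\delta$'' in [B3].

\subsection{Measures and characteristic polynomials}

Give $F$ the self-dual measure for $\psi$ and extend its absolute value to $\overline F$. Differential forms of top degree then define measures. Let $\dim V=n\geq1$, and let $\g$ be the Lie algebra of $G=U(V)$. The form $dY=\bigwedge dY_{ij}$ on $\g\otimes_F E=\End_E(V)$ gives the measure on $\g$ that is self-dual for $\psi(\tr YZ)$. We transport it to $G$ by the exponential. The adjoint orbit of $Y$ carries the Liouville measure of the symplectic form $\tr(Y[A,B])$.

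For $P\in E[T]$ put $P^*(T)=\overline P(-T)$. The characteristic polynomial $P_Y$ of $Y\in\g$ lies in the affine $F$-space $\cc_n$ of monic polynomials of degree $n$ with $P^*=(-1)^nP$. We give $\cc_n$ the measure defined by the wedge product $dP$ of the differentials of the coefficients. For $t\in F^\times$, let $\cc_n(t)$ be the compact open set of polynomials whose roots $\alpha$ all satisfy $|t\alpha|\leq1$. Then
\begin{equation}\tag{1}
\vol\cc_n(t/\lambda)=|\lambda|^{n(n+1)/2}\vol\cc_n(t).
\end{equation}
When $V=W\oplus Ez_0$, we write $\mathsf p$ for the orthogonal projection onto $W$, and $Q_Y$ for the characteristic polynomial of $\mathsf pY\mathsf p$ on $W$.

\begin{lem}
\begin{enumerate}[(i)]
\item On the regular elements of $\g$ (semisimple or not), the measures induced by $dY$ and $dP$ on the fibres of the submersion $Y\mapsto P_Y$ are the Liouville measures.
\item Let $a\in F^\times$, and let $P\in\cc_{n+1}$ and $Q\in\cc_n$ be coprime. Up to unique isomorphism, there is exactly one triple $(V,z_0,Y)$ with $(z_0,z_0)=a$, $P_Y=P$ and $Q_Y=Q$. The vector $z_0$ is cyclic for $Y$.
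\item Let $V=W\oplus Ez_0$. Where $P_Y$ and $Q_Y$ are coprime, the fibres of $Y\mapsto(P_Y,Q_Y)$ are free $U(W)$-orbits, and $dY=dh\,dP\,dQ$ with $dh$ the Haar measure of $U(W)$.
\end{enumerate}
\end{lem}

\pf We begin with (ii). Cramer's rule gives
\begin{equation}\tag{2}
Q_Y/P_Y=\sum_{i\geq0}a^{-1}(z_0,Y^iz_0)\,T^{-i-1}.
\end{equation}
If this fraction is reduced, $z_0$ is cyclic. So necessarily $V=E[T]/(P)$, $z_0=1$, $Y$ is multiplication by $T$, and $(f_1,f_2)$ is the coefficient of $T^{-1}$ in $af_1^*f_2Q/P$. Conversely, this form is hermitian because $(Q/P)^*=-Q/P$, and it is nondegenerate because $P$ and $Q$ are coprime.

The assertions on measures are identities, up to sign, between algebraic differential forms. We may check them at generic points over $\overline F$. At a diagonal matrix with entries $y_1,\dots,y_n$ and Vandermonde determinant $\Delta$, we have $dY=\Delta^2\,dy\,d\dot g$. Here $d\dot g$ is the invariant form on the quotient of $GL_n$ by the diagonal torus. Also $dP=\Delta\,dy$, and the Liouville form is $\Delta\,d\dot g$. This gives (i).

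For (iii), border that diagonal matrix by a column $(b_i)$, a row $(c_i)$ and a corner entry $y_0$. The form $\bigwedge db_i/b_i$ is the invariant form along the orbits of the torus, so $dY=\Delta^2\,dy\,dh\,dy_0\bigwedge d(b_ic_i)$. We have $dQ=\Delta\,dy$. Since $P(y_i)=-b_ic_iQ'(y_i)$, we have $dP=\Delta\,dy_0\bigwedge d(b_ic_i)$ for fixed $Q$. $\blacksquare$

\section{Tempered $L$-packets and the results we use}

\subsection{Parameters and epsilon factors}

All representations of $W_E\times SL_2(\mathbb C)$ below are tempered. We write $\rho^\theta$ for the conjugate dual of $\rho$, and $S_a$ for the irreducible representation of $SL_2(\mathbb C)$ of dimension $a$. Let $\Phi_n$ be the set of representations of dimension $n$ that are conjugate self-dual of sign $(-1)^{n-1}$. Once the parity of $n$ is fixed, an irreducible representation of this sign is called \emph{good}.

The component group of $\varphi\in\Phi_n$ has a basis over $\mathbb Z/2$ indexed by the distinct good summands of $\varphi$. A \emph{label} is a character $\eta$ of this group. We regard it as a function on the good summands, extended multiplicatively to sums of good summands. We call $\varphi$ \emph{discrete} if it is a sum of distinct good representations. In general
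\begin{equation}\tag{1}
\varphi=\varphi_0\oplus\bigoplus_j(\tau_j\oplus\tau_j^\theta),
\end{equation}
with the $\tau_j$ irreducible and with a unique discrete $\varphi_0$, the \emph{core} of $\varphi$. The value of $\eta$ on the central element $z_\varphi$ is $\eta(\varphi_0)$.

Put $\epsilon(\rho)=\epsilon(1/2,\rho,\psi^E)$. Since $\psi^E$ is trivial on $F$, we have $\epsilon(\rho\oplus\rho^\theta)=1$ [GGP, \S5]. So if $\rho\simeq\rho^\theta$, then $\epsilon(\rho\otimes\varphi)$ is a sign that depends only on $\rho$ and the core of $\varphi$. In particular $\epsilon_{\varphi,\varphi'}(z_\varphi)=\epsilon(\varphi\otimes\varphi')$. For a ramified character $\chi$ of $E^\times/F^\times$, the definition of epsilon factors gives
\begin{equation}\tag{2}
\epsilon(S_2)=-1,\qquad\epsilon(\chi\otimes S_2)=1.
\end{equation}

\subsection{The Langlands correspondence}

We use the following parts of [Mo] and [KMSW, Theorem 1.6.1]; see also the summary in [GI, \S2]. The statements on which those works were conditional are treated in [AGIKMS] and [HD]. We identify representations of general linear groups with their parameters, and write $\rtimes$ for normalized parabolic induction.

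\begin{itemize}
\item[(L1)] The irreducible tempered representations of the groups $U(V)$ with $\dim V=n$ correspond bijectively to the pairs $(\varphi,\eta)$, $\varphi\in\Phi_n$. The representation $\pi(\varphi,\eta)$ lives on the space with $\mu(V)=\eta(z_\varphi)$. It is square-integrable exactly when $\varphi$ is discrete. The trivial representations of $U(1)$ and of the compact $U(2)$ have parameters $S_1$ and $S_2$.
\item[(L2)] The representation $\tau\rtimes\pi(\varphi,\eta)$ is the direct sum of the $\pi(\varphi\oplus\tau\oplus\tau^\theta,\eta_1)$, where $\eta_1$ runs over the labels extending $\eta$.
\item[(L3)] The representation $\pi(\varphi,1)$ is generic for the datum of 1.1 [Mo, Corollary 9.2.4].
\item[(L4)] Let $\Theta^V_\varphi$ be the sum of the characters of the representations of $U(V)$ with parameter $\varphi$. Suppose $\dim V=\dim V_1$ and $\Theta_\varphi^V(f)=\Theta_\varphi^{V_1}(f_1)$ for all $\varphi$. Then $f$ and $f_1$ have the same stable orbital integrals, up to a sign depending only on $V$ and $V_1$.
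\end{itemize}

Property (L4) combines the character identity between inner forms with the density of stable tempered characters (cf.\ [Ar]). We write $\Pi(\varphi)$ for the set of all $\pi(\varphi,\eta)$, on both spaces.

\subsection{Normalization of the labels}

In [B3] the theorem is stated for any parametrization satisfying stability and the ordinary and twisted endoscopic character identities, up to constants. As noted in [B3, 7.3], linear independence of characters shows that these identities determine the packets. They also determine the labels on each space, up to translation by a label trivial on $z_\varphi$. It therefore suffices to treat the correspondence of 2.2, with the translations fixed as in [B3]. There are three cases.

\begin{itemize}
\item If $\mu(V)=1$, the normalization is (L3).
\item If $\mu(V)=-1$ and $\dim V$ is odd, one rescales the form to return to the first case, and multiplies the labels by $\rho\mapsto(-1)^{\dim\rho}$. The result agrees with 2.2; see [GI, \S2.4].
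\item If $\mu(V)=-1$ and $\dim V$ is even, one chooses for each nonempty packet a distinguished pair $(\pi,\pi')$, with $\pi$ in the packet and $\pi'$ on a space of dimension $\dim V-1$. One then translates the labels so that $\pi$ has label $\epsilon_{\varphi,\varphi'}$.
\end{itemize}

We keep the labels of 2.2 until Section 5, where we make this last translation.

\subsection{Harmonic analysis}

Twisting the $\tau_j$ in 2.1(1) by unitary unramified characters, we obtain a \emph{family} $\mathcal D\subset\Phi_n$. It is the quotient of a compact torus by a finite group. For $\pi_0\in\Pi(\varphi_0)$ put $I(\varphi,\pi_0)=\tau_1\times\tau_2\times\dots\rtimes\pi_0$. The constituents of these representations, for $\varphi\in\mathcal D$ and fixed $\pi_0$, form a \emph{component} of the tempered dual. We need four classical results.

\begin{itemize}
\item[(H1)] \emph{The Plancherel formula} [W2]. We have $f(1)=\int\tr\pi(f)\,d\pi$. Components are open in the tempered dual. On a component, $d\pi$ is given by a finite nonzero measure $d_{\pi_0}\varphi$ on $\mathcal D$, and $I(\varphi,\pi_0)$ is irreducible almost everywhere.
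\item[(H2)] \emph{The trace Paley--Wiener theorem} ([BDK], in the form used in [Ar]). Fix $(\mathcal D,\pi_0)$ and a trigonometric polynomial $a$ on $\mathcal D$. There is $f\in C_c^\infty(G)$ with $\tr I(\varphi,\pi_0)(f)=a(\varphi)$ on $\mathcal D$, for which the corresponding traces vanish for every other pair $(\mathcal D',\pi_0')$.
\item[(H3)] \emph{Fourier transform and inner forms} [W1, \S1]. Suppose $\dim V=\dim V_1$. If two test functions on $\mathfrak u(V)$ and $\mathfrak u(V_1)$ have the same stable orbital integrals, then so do their Fourier transforms, up to a constant of modulus one independent of the functions.
\item[(H4)] \emph{The local character expansion} ([Ro], [MW], and [V1] for $p=2$). Near the identity, the character of an irreducible representation is a linear combination of Fourier transforms of Liouville measures of nilpotent orbits. If the representation is generic for a Whittaker datum, the corresponding regular nilpotent orbit has coefficient $1$.
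\end{itemize}

\subsection{Three properties of the multiplicity}

\begin{itemize}
\item[(M1)] For irreducible representations, $m(\pi,\sigma)\leq1$ ([AGRS], [GGP, \S15]).
\item[(M2)] For tempered representations, $m(\tau\rtimes\pi,\sigma)=m(\pi,\sigma)$, whichever space is the larger ([B1, \S15], [B4, Proposition 7.4.1 and Corollary 7.6.1]).
\item[(M3)] Let $V=W\oplus Ez_0$, $G=U(V)$ and $H=U(W)$. For irreducible tempered $\pi$, respectively $\sigma$, there are isomorphisms of unitary representations
$$\pi|_H\simeq\int^\oplus_{m(\pi,\sigma)=1}\bar\sigma\,d\sigma,\qquad\Ind_H^G\bar\sigma\simeq\int^\oplus_{m(\pi,\sigma)=1}\pi\,d\pi.$$
In particular, every $\pi$ and every $\sigma$ belongs to a distinguished pair.
\end{itemize}

To obtain (M3), apply the Plancherel formula of $H$, respectively $G$. It decomposes the inner product by means of the forms $\int_H\langle hv,v'\rangle\langle hw,w'\rangle\,dh$ on $\pi\otimes\sigma$. These forms converge, are positive semidefinite, and are nonzero exactly when $m(\pi,\sigma)\ne0$ ([SV, \S\S6.2, 6.4], [B4, Theorem 7.2.1]). They have rank at most one by (M1). The same holds for $GL_n\subset GL_{n+1}$, where $m=1$ for all tempered pairs [JPSS].

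\subsection{Three global results}

Let $\dot F\neq\mathbb Q$ be a totally real field with ad\`ele ring $\A$, and let $\dot E$ be a totally imaginary quadratic extension of $\dot F$. All global hermitian spaces are totally positive definite, so the automorphic quotients of their unitary groups are compact. A global choice of $\psi$, $\delta$ and $\nu$ fixes labels and root numbers at all places.

Labels are trivial at split places. Outside a finite set of places, which depends only on these choices and on the space $\dot W$, the tempered spherical representations are the $\pi(\varphi,1)$ with $\varphi$ unramified. At each place the central value of a label is a sign $\mu(\dot W_v)$, and $\prod_v\mu(\dot W_v)=1$.

\begin{itemize}
\item[(G1)] Let $\dot\pi$ be an automorphic representation of $U(\dot V)$, with $\dim\dot V=d$, which is supercuspidal at a split place. There is a cuspidal representation $\dot\varphi'$ of $GL_d(\A_{\dot E})$, conjugate self-dual of sign $(-1)^{d-1}$, such that each $\dot\pi_v$ is tempered with parameter $\dot\varphi'_v$.
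\item[(G2)] Let $\dot\varphi_1,\dots,\dot\varphi_r$ be distinct, everywhere tempered, conjugate self-dual cuspidal representations of sign $(-1)^{n-1}$, whose degrees add up to $n=\dim\dot W$. A representation $\dot\sigma=\bigotimes_v\pi(\bigoplus_i\dot\varphi_{i,v},\eta_v)$ of $U(\dot W)(\A)$ is automorphic if $\prod_v\eta_v(\dot\varphi_{i,v})=1$ for every $i$.
\item[(G3)] Let $\dot V$ be the sum of $\dot W$ and a line, and let $\dot\pi$ and $\dot\sigma$ be as above. If integration over $U(\dot W)(\dot F)\backslash U(\dot W)(\A)$ is nonzero on $\dot\pi\otimes\dot\sigma$, then $\prod_iL(1/2,\dot\varphi_i\times\dot\varphi')\neq0$.
\end{itemize}

Statements (G1) and (G2) belong to the global classification ([Mo], [KMSW, Theorem 1.7.1], [CZ]). The parameter in (G1) is cuspidal because base change is compatible with the split places [La, Corollaire 5.3]. It is tempered by [HT, Corollary VII.1.11]. Statement (G3) is proved in [IY] with Eisenstein series, following [GJR].

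Each factor in (G3) is finite, hence nonzero. Conjugate self-duality and the functional equation then give
\begin{equation}\tag{1}
\prod_{v\text{ nonsplit}}\epsilon(\dot\varphi_{i,v}\otimes\dot\varphi'_v)=1\qquad\text{for every }i.
\end{equation}
Indeed, the two places above a split place carry dual representations and inverse additive characters, so their root numbers cancel.

\section{The labels of a distinguished pair}

\subsection{Poincar\'e series}

In the setting of 2.6, we take the following data:
\begin{itemize}
\item $G=U(\dot V)$, and a subgroup $H$ which is either trivial or $U(\dot W)$, with $\dot V=\dot W\oplus\dot Ez_0$;
\item an everywhere tempered automorphic representation $\dot\sigma$ of $H$;
\item a finite set $S$ of nonsplit places, containing the real places;
\item for $v\in S$, an irreducible tempered representation $\pi_v$ of $G_v$, with $m(\pi_v,\dot\sigma_v)=1$ if $H\neq1$.
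\end{itemize}
At each nonsplit $v\notin S$, we assume that $\dot E/\dot F$ is unramified, that a fixed lattice in $\dot V$ compatible with the decomposition is self-dual, and that $\dot\sigma_v$ is spherical. At a real place, a component means a single representation.

\begin{lem}
There is an automorphic representation $\dot\pi$ of $G$ with a nonzero $H$-period against $\dot\sigma$, which is supercuspidal at a split place, spherical at the nonsplit places outside $S$, and in the component of $\pi_v$ at each $v\in S$.
\end{lem}

\pf Choose distinct split places $u$ and $u'$, and put $S'=S\cup\{u\}$. By (M2) and (M3), we can move each $\pi_v$ inside its component and choose a supercuspidal $\pi_u$ so that $\pi_{S'}$ is weakly contained in $\Ind_{H_{S'}}^{G_{S'}}\overline{\dot\sigma}_{S'}$. If $H=1$, use (H1) instead.

Let $\phi$ be a smooth vector of $\Ind_{H(\A)}^{G(\A)}\overline{\dot\sigma}$ with compact support modulo $H(\A)$. Put
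$$\mathcal P\phi(g)=\sum_{\gamma\in H(\dot F)\backslash G(\dot F)}\phi(\gamma g)(1).$$
Unfolding shows that $\mathcal P\phi$ is orthogonal to every automorphic representation whose period against $\dot\sigma$ vanishes.

Take $\phi=\phi_{S'}\otimes\phi^{S'}$, where $\phi^{S'}$ is a $K$-invariant unit vector supported on $H(\A^{S'})K$. Here $K=\prod_{v\notin S'}K_v$ is compact open and hyperspecial at the nonsplit places. Let $g$ range over a compact subset of $G_{S'}$. Then $\langle g\mathcal P\phi,\mathcal P\phi\rangle$ unfolds to a sum over the $\gamma$ lying in $H(\A)CKH(\A)$, for a compact set $C\subset G_{S'}$ independent of $K$. The term $\gamma=1$ is $\langle g\phi_{S'},\phi_{S'}\rangle$.

Write $H(\A)=H(\dot F)\Omega$ with $\Omega$ compact. The double cosets that occur are represented by the finitely many rational points of $\Omega CK\Omega^{-1}$. Since $H_{u'}$ is closed in $G_{u'}$, those outside $H(\dot F)$ disappear when $K_{u'}$ is small enough. For such $K$,
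$$\langle g\mathcal P\phi,\mathcal P\phi\rangle=\langle g\phi_{S'},\phi_{S'}\rangle.$$

It follows that $\pi_{S'}$ is a limit of local components of automorphic representations which have a nonzero period and are spherical at the nonsplit places outside $S$. Supercuspidal representations form an open subset of the unitary dual, so these automorphic representations are eventually supercuspidal at $u$. They are then tempered by (G1). By (H1), they eventually lie in the required components. $\blacksquare$

\subsection{Comparison of two distinguished pairs}

Fix a relevant pair $W\subset V$ of dimensions $n\geq1$ and $n+1$. Consider:
\begin{itemize}
\item a distinguished pair $(\sigma,\pi)$, with $\sigma=\pi(\varphi,\eta)$ on $U(W)$ and $\pi$ of parameter $\varphi'$ on $U(V)$;
\item a decomposition $\varphi=\varphi_1\oplus\dots\oplus\varphi_r$, in which each block $\varphi_i$ is a nonzero sum of distinct good representations.
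\end{itemize}
Different blocks may have summands in common. Put $n_i=\dim\varphi_i$.

\begin{prop}
The signs $\epsilon(\varphi_i\otimes\varphi')$ depend only on $W$ and on the list $(n_j,\eta(\varphi_j))_{1\leq j\leq r}$.
\end{prop}

\pf We first make choices that depend only on $W$ and the list.

Choose $\dot E/\dot F$ as in 2.6, with a place $v_0$ giving $E/F$. By weak approximation, choose definite spaces $\dot W\subset\dot V$ and global $\psi,\delta,\nu$ which give our spaces, labels and root numbers at $v_0$. Choose a Hecke character $\kappa$ of $\dot E$ extending the quadratic character of $\dot E/\dot F$. Let $S$ be a finite set of nonsplit places containing $v_0$, a second finite place $v_1$, the real places, and every nonsplit place where one of these data is ramified or which is excluded in 2.6.

For $v\in S\setminus\{v_0\}$, choose a representation $\sigma_v=\pi(\varphi_v,\eta_v)$ of $U(\dot W_v)$ whose parameter is a sum of $n$ distinct good characters. At a real place any irreducible representation will do. Group the characters into blocks $\varphi_{i,v}$ of sizes $n_i$. We choose the label at $v_1$ last, so that
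\begin{equation}\tag{1}
\eta(\varphi_i)\prod_{v\in S\setminus\{v_0\}}\eta_v(\varphi_{i,v})=1\qquad\text{for every }i.
\end{equation}
This label does give a representation of $U(\dot W_{v_1})$, because $\prod_v\mu(\dot W_v)=1$. Finally, for $v\in S\setminus\{v_0\}$, choose a tempered $\pi_v$ with $m(\pi_v,\sigma_v)=1$, and call its parameter $\varphi'_v$. It exists by (M3), or by Frobenius reciprocity at a real place.

Now place the given $\sigma$, $\pi$ and $\varphi_i$ at $v_0$. For every $v\in S$, the parameter $\varphi_{i,v}\otimes\kappa_v^{n-n_i}$ is discrete for $U(n_i)$. It is thus the parameter of a square-integrable representation of the unitary group of the standard definite space $\dot E^{n_i}$ at $v$. Such a representation is alone in its component. Apply Lemma 3.1.1 with $H=1$, then (G1), and twist back by $\kappa^{n_i-n}$. We obtain a tempered cuspidal $\dot\varphi_i$ of sign $(-1)^{n-1}$, equal to $\varphi_{i,v}$ at $v\in S$ and unramified at the other nonsplit places. The $\dot\varphi_i$ are distinct, since they differ at a real place.

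By (1) and (G2), there is an automorphic $\dot\sigma$ with parameter $\bigoplus\dot\varphi_i$, equal to $\sigma_v$ at $v\in S$ and spherical at the other nonsplit places. Apply Lemma 3.1.1 to $\dot\sigma$ and the $\pi_v$. For $v\in S$, the parameter of the resulting $\dot\pi_v$ has the same core as $\varphi'_v$. At the other nonsplit places the root numbers are $1$. So 2.6(1) becomes
$$\epsilon(\varphi_i\otimes\varphi')=\prod_{v\in S\setminus\{v_0\}}\epsilon(\varphi_{i,v}\otimes\varphi'_v).$$
The right-hand side involves only our initial choices. $\blacksquare$

\subsection{Determination of the constants}

\begin{prop}
For each Witt class there is a sign $c$ with the following property. Let $(\sigma,\pi)$ be any distinguished pair, where $\sigma=\pi(\varphi,\eta)$ lives on a space $W$ of this class and $\pi$ has parameter $\varphi'$. Then every good summand $\rho$ of $\varphi$ satisfies
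$$\epsilon(\rho\otimes\varphi')=c^{\dim\rho}\,\eta(\rho).$$
Moreover $c=1$, except possibly when $\dim W$ is even and $\mu(W)=-1$.
\end{prop}

\pf By (L2) and (M2), we can add a summand $\tau\oplus\tau^\theta$ to $\varphi$ or to $\varphi'$, or remove one, and obtain another distinguished pair. As long as $\rho$ remains a summand of $\varphi$, neither $\eta(\rho)$ nor $\epsilon(\rho\otimes\varphi')$ changes. We may therefore assume, when convenient, that all summands of $\varphi$ are good, that $n=\dim W\geq2$, and that $\dim\varphi'=n+1$.

\medskip
\emph{Step 1.} Fix such a $W$. Suppose first that $\varphi$ is a sum of distinct good characters, and let $\chi$ be one of them. Apply Proposition 3.2.1 with two blocks, $\chi$ and its complement. As $\eta(z_\varphi)=\mu(W)$, the list is determined by $\eta(\chi)$. Both values of $\eta(\chi)$ occur, by (L1) and (M3). Hence there are unique $c\in\{\pm1\}$ and $k\in\{0,1\}$, depending only on $W$, such that $\epsilon(\chi\otimes\varphi')=c\,\eta(\chi)^k$.

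For general $\varphi$, take its irreducible summands as blocks. By (L1) and (M3), there is another distinguished pair with the same list, whose parameter on $W$ is a sum of distinct good characters. Proposition 3.2.1 and the multiplicativity of $\epsilon$ give
\begin{equation}\tag{1}
\epsilon(\rho\otimes\varphi')=c^{\dim\rho}\,\eta(\rho)^k.
\end{equation}
Adding summands as above shows that $W$ and $W\oplus\mathbb H$ have the same $(c,k)$. So (1) holds for all distinguished pairs, with constants depending only on the Witt class.

\medskip
\emph{Step 2: $k=1$.} Let $a\in\{1,2\}$ have parity opposite to that of $\dim W$. The parameter $\varphi'=S_a$ is discrete, so it occurs on the space of dimension $a$ and sign $\mu(W)$. By (M3), this representation has a partner on the relevant space of dimension $a+1$. We may add $\rho\oplus\rho$ to the parameter of the partner, so (1) holds for every good $\rho$.

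Take $\rho=S_{3-a}$, and then $\rho=\chi\otimes S_{3-a}$ with $\chi$ as in 2.1(2). These have the same dimension, but $\epsilon(\rho\otimes\varphi')$ is $-1$ for the first and $1$ for the second. Hence $k\neq0$.

\medskip
\emph{Step 3: the sign $c$.} In each case one example with $\dim\rho=1$ is enough.
\begin{itemize}
\item $\dim W$ odd, $\mu(W)=1$. Pair the trivial representation of $U(1)$ with the zero space. Then $\eta(S_1)=1$ and $\varphi'=0$, so $c=1$.
\item $\dim W$ odd, $\mu(W)=-1$. Pair the trivial representations of $U(1)$ and of the compact $U(2)$. Then $\eta(S_1)=-1=\epsilon(S_2)$, so $c=1$.
\item $\dim W$ even, $\mu(W)=1$. Lemma A.1 gives a distinguished pair with $\varphi=\chi\oplus\chi$, $\varphi'=S_1$ and $\eta(\chi)=\epsilon(\chi)$, so $c=1$. $\blacksquare$
\end{itemize}

\section{Representations of bounded level}

In this section $\dim V\geq1$ and $G=U(V)$. There is no restriction on $p$ or on the ramification of $E/F$.

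\subsection{The complex of self-dual norms}

The points of the building of $PGL_E(V)$ are the homothety classes of norms on $V$. Its simplices are the periodic lattice chains. For a point $x$, let $\mathfrak A_x\subset\End_E(V)$ be the order of operators of norm at most $1$. It is constant on open simplices and grows on passing to a face. In a basis that splits two norms $x$ and $y$, it is defined by linear inequalities in the logarithms of the norms of the basis vectors. Hence
\begin{equation}\tag{1}
\mathfrak A_x\cap\mathfrak A_y\subset\mathfrak A_z\qquad\text{for }z\in[x,y].
\end{equation}

Hermitian duality is a simplicial isometry $x\mapsto x^\#$, and $\mathfrak A_{x^\#}$ is the adjoint of $\mathfrak A_x$. Let $X_V$ be the fixed set of this involution. It is convex, and is triangulated by its intersections with the open simplices, which we call \emph{cells}.

The stabilizer of a cell in $G$ is compact and open, and there are finitely many orbits of cells. Indeed, a self-dual chain contains a lattice $\Lambda$ with $\varpi_E\Lambda^\#\subset\Lambda\subset\Lambda^\#$, and each lattice lies in finitely many chains. The Gram matrices of such lattices form a compact set in which isometry classes are open, so there are finitely many classes.

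Let $B\subset\End_E(V)$ be stable, up to signs, under taking adjoints. By (1),
$$X(B)=\{x\in X_V:B\subset\mathfrak A_x\}$$
is a convex subcomplex. It has two further properties.
\begin{itemize}
\item It is nonempty exactly when $B$ preserves a lattice. For if $B\subset\mathfrak A_x$ for some point $x$ of the building, the midpoint of $[x,x^\#]$ lies in $X(B)$.
\item It is finite if $B$ generates the $E$-algebra $\End_E(V)$. For then $B$ preserves only finitely many lattices up to homothety.
\end{itemize}
In particular, for a fixed $x_0\in X_V$, the finite convex complexes $\Sigma_j=X(\varpi_F^j\mathfrak A_{x_0})$ exhaust $X_V$.

Put $L_x=\g\cap\mathfrak A_x$, and let $L_x^\perp$ be its dual for $\psi(\tr YZ)$. For small $t\in F^\times$ set
$$K_x=\exp(tL_x^\perp).$$
We also write $L_C$ and $K_C$ for a cell $C$. There are finitely many orbits of cells, so the Campbell--Hausdorff formula gives the following for all small $t$. Each $K_C$ is a compact open subgroup. For $z\in\overline C$, the group $K_z$ is normal in $K_C$, and $\exp$ induces a group isomorphism $tL_C^\perp/tL_z^\perp\simeq K_C/K_z$. We claim that
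\begin{equation}\tag{2}
K_zK_y\subset K_xK_y\qquad\text{for }z\in[x,y].
\end{equation}
By subdividing $[x,z]$, we may assume that $x$ and $z$ lie in one closed cell $\overline C$. By (1), any $A\in tL_z^\perp$ is a sum $A_1+A_2$ with $A_1\in tL_x^\perp$ and $A_2\in tL_y^\perp$. Then $A_2\in tL_C^\perp$, so $\exp A\in K_x\exp A_2\subset K_xK_y$. This proves (2).

\subsection{Projectors}

Let $e_x$, or $e_C$, be the idempotent $\vol(K_x)^{-1}1_{K_x}$. For a finite convex subcomplex $\Sigma$ of $X_V$, put
$$e_\Sigma=\sum_{C\subset\Sigma}(-1)^{\dim C}e_C.$$

\begin{lem}
In any unitary representation of $G$, the element $e_\Sigma$ acts as the orthogonal projection onto the sum of the spaces of $K_y$-fixed vectors, $y\in\Sigma$.
\end{lem}

\pf The operator is self-adjoint and its image lies in this sum. It is therefore enough to show that $e_\Sigma*e_y=e_y$ for $y\in\Sigma$. The product $e_x*e_y$ is the uniform probability measure on the set $K_xK_y$. Let $R$ be one of the finitely many sets of this form with $x\in\Sigma$. By (2), the subcomplex $\{x\in\Sigma:K_xK_y\subset R\}$ is star-shaped about $y$, so its Euler characteristic is $1$. By induction on $R$ under inclusion, the sum of $(-1)^{\dim C}$ over the cells with $K_CK_y=R$ is $1$ if $R=K_y$ and $0$ otherwise. $\blacksquare$

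\medskip

For an irreducible $\pi$, put $\one_t(\pi)=1$ if $\pi^{K_x}\neq0$ for some $x\in X_V$, and $\one_t(\pi)=0$ otherwise. This function is supported on finitely many components. Define
$$J_t(f)=\int\one_t(\pi)\tr\pi(f)\,d\pi,\qquad f\in C_c^\infty(G).$$
Let $\mathcal U\subset\g$ be the set of elements whose eigenvalues are bounded by a fixed small constant. Then $\exp$ is a measure-preserving homeomorphism from $\mathcal U$ onto an open and closed subset of $G$. We take $t$ so small that $\mathcal U$ contains every $tL_x^\perp$, and we put
$$\hat f(Y)=\int_{\mathcal U}f(\exp A)\,\psi(\tr AY)\,dA.$$

\begin{lem}
With $n=\dim V$, we have $\displaystyle J_t(f)=\int_{P_Y\in\cc_n(t)}\hat f(Y)\,dY$.
\end{lem}

\pf The space $\sum_x\pi^{K_x}$ is $G$-stable. By Lemma 4.2.1, the projections $\pi(e_{\Sigma_j})$ therefore converge strongly to the scalar $\one_t(\pi)$. Dominated convergence in the Plancherel formula gives $J_t(f)=\lim_j(e_{\Sigma_j}*f)(1)$. Fourier inversion on $\g$ gives
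$$(e_{\Sigma_j}*f)(1)=\int_\g\hat f(Y)\sum_{C\subset\Sigma_j}(-1)^{\dim C}1_{L_C}(tY)\,dY.$$
The inner sum is the Euler characteristic of the convex complex $\Sigma_j\cap X(\{tY\})$. It is $1$ if this complex is nonempty and $0$ otherwise. Finally, $X(\{tY\})$ is nonempty exactly when $P_Y\in\cc_n(t)$. $\blacksquare$

\subsection{A measure on the set of parameters}

\begin{lem}
On a family $\mathcal D\subset\Phi_n$ with core $\varphi_0$, the measure $\one_t(I(\varphi,\pi_0))\,d_{\pi_0}\varphi$ is independent of $\pi_0\in\Pi(\varphi_0)$.
\end{lem}

\pf Let $\pi_0,\pi_1\in\Pi(\varphi_0)$, and let $a$ be a trigonometric polynomial on $\mathcal D$. Take the functions $f_0$ and $f_1$ given by (H2). They may live on different groups. By (L2), the stable character of $\varphi$ takes the same value on both, namely $a(\varphi)$ on $\mathcal D$ and $0$ elsewhere.

By (L4) and (H3), the stable orbital integrals of $\hat f_0$ and $\hat f_1$ agree up to a constant of modulus one, independent of $a$. By Lemma 4.2.2, so do $J_t(f_0)$ and $J_t(f_1)$. These two numbers are the integrals of $a$ against the two measures. The functions $a$ are dense and both measures are positive, so the measures are equal. $\blacksquare$

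\medskip

Let $\beta_t$ be the measure on $\Phi_n$ obtained in this way. In particular,
\begin{equation}\tag{1}
J_t(f)=\int_{\Phi_n}\Theta_\varphi^V(f)\,d\beta_t(\varphi).
\end{equation}
Each family has positive measure once $t$ is small. This is because $K_{x_0}$ shrinks to $\{1\}$, while the restriction of $I(\varphi,\pi_0)$ to a compact subgroup is constant along the family.

\subsection{Whittaker models and an upper bound}

\begin{prop}
We have $\beta_t(\Phi_n)\leq\vol\cc_n(t)$.
\end{prop}

\pf Take $V$ of dimension $n$ with $\mu(V)=1$. Let $\mathcal O$ be the regular nilpotent orbit attached to our Whittaker datum, and let $Y_0\in\mathcal O$. Choose a lattice $L\subset\g$ so small that $Y_0+L$ consists of regular elements and meets no other nilpotent orbit. Let $b>0$ be the Liouville measure of $\mathcal O\cap(Y_0+L)$.

For a small square $\lambda\in F^\times$, define $f_\lambda$, supported on $\exp(\lambda L^\perp)$, by
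$$f_\lambda(\exp A)=\vol(\lambda L^\perp)^{-1}\,\psi(-\lambda^{-1}\tr AY_0).$$
Then $\hat f_\lambda$ is the characteristic function of $\lambda^{-1}(Y_0+L)$. The higher Campbell--Hausdorff terms are $O(\lambda^2)$, so $f_\lambda$ is the idempotent of a character of a compact open subgroup. Hence $\tr\pi(f_\lambda)\geq0$ for all $\pi$.

By (L3) and (H4), for each $\varphi$ and all small enough $\lambda$, the trace of $f_\lambda$ on $\pi(\varphi,1)$ is $b\,|\lambda|^{-n(n-1)/2}$. Fatou's lemma, 4.3(1) and Lemma 4.2.2 now give
\begin{align*}
b\,\beta_t(\Phi_n)&\leq\liminf_{\lambda\to0}|\lambda|^{n(n-1)/2}J_t(f_\lambda)\\
&=\liminf_{\lambda\to0}|\lambda|^{-n(n+1)/2}\vol\{Y\in Y_0+L:P_Y\in\cc_n(t/\lambda)\}.
\end{align*}
By Lemma 1.2.1(i), the image in $\cc_n$ of the measure on $Y_0+L$ has a locally constant density, whose value at the polynomial $T^n$ is $b$. The sets $\cc_n(t/\lambda)$ shrink to $T^n$. By 1.2(1), the limit is $b\vol\cc_n(t)$. $\blacksquare$

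\subsection{An Euler--Poincar\'e function and a lower bound}

For parameters $\varphi$ and $\varphi'$ whose dimensions have opposite parities, let $M(\varphi,\varphi')$ be the number of distinguished pairs in $\Pi(\varphi)\times\Pi(\varphi')$. All relevant pairs of spaces are included in this count.

\begin{prop}
For $n\geq1$ and small $t$,
$$\int_{\Phi_{n+1}\times\Phi_n}M\,d\beta_t\,d\beta_t\geq\vol\cc_{n+1}(t)\cdot\vol\cc_n(t).$$
\end{prop}

\pf Fix one of the two relevant pairs $V=W\oplus Ez_0$ with $\dim W=n$, and put $H=U(W)$. Let $X=X(\{\mathsf p\})\subset X_V$ be the complex of self-dual norms split by this decomposition. The lattice argument of 4.1, applied to $W$ and to $Ez_0$, shows that $H$ has finitely many orbits of cells in $X$.

A point $x\in X$ restricts to a point $x_W\in X_W$, and $\mathsf pL_x\mathsf p=L_{x_W}$. Hence $L_{x_W}^\perp\subset L_x^\perp$ and $K_{x_W}\subset K_x$. Writing $H_C$ for the stabilizer of a cell, define
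$$f=\sum_{C\in H\backslash X}\frac{(-1)^{\dim C}}{\vol(H_C)}\,e_C\in C_c^\infty(G).$$
We estimate $f(1)$ spectrally and compute it geometrically.

\medskip
\emph{The spectral side.} Let $\pi$ be irreducible and tempered, and put
$$Z=\{\sigma:m(\pi,\sigma)=\one_t(\sigma)=1\}.$$
This set has finite Plancherel measure. Let $\mathcal H=\int_Z^\oplus\bar\sigma\,d\sigma$ be the corresponding part of $\pi|_H$ in (M3). It contains $\pi^{K_x}$ for every $x\in X$, since $K_{x_W}\subset K_x$.

Choose $\zeta\in\mathcal H$ whose components are all unit vectors. Then $\|\zeta\|^2=\vol Z$, and the Plancherel formula for $H$ gives
$$\int_H|\langle v,h\zeta\rangle|^2\,dh=\|v\|^2\qquad(v\in\mathcal H).$$
Summing over an orthonormal basis of $\pi^{K_C}$, we find
$$\tr\pi(e_C)=\int_H\|e_Ch\zeta\|^2\,dh=\vol(H_C)\sum_{C'\in H\cdot C}\langle e_{C'}\zeta,\zeta\rangle.$$
The following series therefore converges absolutely, and Lemma 4.2.1 bounds its sum:
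$$\tr\pi(f)=\sum_{C\subset X}(-1)^{\dim C}\langle e_C\zeta,\zeta\rangle=\lim_j\langle e_{\Sigma_j\cap X}\,\zeta,\zeta\rangle\leq\|\zeta\|^2=\vol Z.$$
Also $\pi(f)=0$ if $\one_t(\pi)=0$. Integrating over $\pi$ gives
\begin{equation}\tag{1}
f(1)\leq\iint\one_t(\pi)\,\one_t(\sigma)\,m(\pi,\sigma)\,d\pi\,d\sigma.
\end{equation}

\emph{The geometric side.} We have $e_C(1)=\vol(t^{-1}L_C)$. By Lemma 1.2.1(iii),
$$\vol(t^{-1}L_C)=\vol(H_C)\int\#\{C'\in H\cdot C:tY\in L_{C'}\}\,dP\,dQ.$$
Here $(P,Q)$ runs over the coprime pairs that occur for $(V,z_0)$, and $Y$ is any point in the fibre. Since $z_0$ is cyclic, the operators $Y^i(1-\mathsf p)Y^j$ span $\End_E(V)$. So the convex complex $X(\{\mathsf p,tY\})$ is finite, and $f(1)$ is the integral of its Euler characteristic.

This complex is nonempty exactly when $(P,Q)\in\cc_{n+1}(t)\times\cc_n(t)$. The condition is necessary, since $tY$ and $t\mathsf pY\mathsf p$ must preserve a lattice. If it holds, then $\mathcal O_E[tY]z_0$ is a lattice. By 1.2(2) applied to $tY$, this lattice is stable under $1-\mathsf p$.

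Thus $f(1)$ is the volume of the part of $\cc_{n+1}(t)\times\cc_n(t)$ that occurs for $(V,z_0)$. By Lemma 1.2.1(ii), almost every $(P,Q)$ occurs for exactly one of the two relevant pairs. Adding the two inequalities (1) and applying Lemma 4.3.1 proves the proposition. $\blacksquare$

\section{Proof of the Gan--Gross--Prasad conjecture}

\subsection{The theorem}

We now normalize the labels as in 2.3. In view of (M1), Theorem 1 is equivalent to the following statement.

\begin{theo}
Let $\varphi$ and $\varphi'$ be tempered parameters of even and odd dimension respectively. There is exactly one distinguished pair in $\Pi(\varphi)\times\Pi(\varphi')$. It lives on the spaces of sign $\mu=\epsilon(\varphi\otimes\varphi')$, and its labels are $\epsilon_{\varphi,\varphi'}$ and $\epsilon_{\varphi',\varphi}$.
\end{theo}

\subsection{Proof of Theorem 5.1.1}

Consider a distinguished pair in $\Pi(\varphi)\times\Pi(\varphi')$, and apply Proposition 3.3.1 to each member. On the odd space the label is $\epsilon_{\varphi',\varphi}$. Evaluating it at $z_{\varphi'}$ gives $\mu=\epsilon(\varphi\otimes\varphi')$. On the even space, the label in the sense of 2.2 is $c^{\dim}\epsilon_{\varphi,\varphi'}$, where $c=1$ if $\mu=1$.

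If $\mu=-1$, the same formula applies to the pair chosen in 2.3. So the translation made there is by $c^{\dim}$, whichever pair was chosen. In both cases the normalized label is $\epsilon_{\varphi,\varphi'}$. This proves the assertions on the sign and the labels, and shows that $M\leq1$ everywhere.

It remains to show that $M(\varphi,\varphi')\neq0$. By (L2), (M1) and (M2), the number $M$ depends only on the two cores. We may thus assume that the dimensions are $n+1$ and $n\geq1$, in some order. Propositions 4.4.1 and 4.5.1 give
$$\int_{\Phi_{n+1}\times\Phi_n}M\,d\beta_t\,d\beta_t\geq\vol\cc_{n+1}(t)\cdot\vol\cc_n(t)\geq\beta_t(\Phi_{n+1})\,\beta_t(\Phi_n).$$
Since $M\leq1$ and the measures are finite, $M=1$ almost everywhere. But $M$ is constant on the product of the families of $\varphi$ and $\varphi'$, and this product has positive measure for small $t$. Hence $M(\varphi,\varphi')=1$. $\blacksquare$

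\appendix
\section{An epsilon factor for $U(1)\subset U(1,1)$}

In $\mathbb H$ put $z_0=z_1+\frac\nu2z_{-1}$. Then $(z_0,z_0)=\nu$, so $\mathbb H$ and the line $z_0^\perp$ form a relevant pair. The group $U(z_0^\perp)$ is the stabilizer of $z_0$, and it is compact. Let $\chi$ be a character of $E^\times$ extending $\omega$. By (L2), $\chi\rtimes1=\sigma^+\oplus\sigma^-$, where $\sigma^\pm$ has parameter $\chi\oplus\chi$ and label $\eta(\chi)=\pm1$.

\begin{lema}
The representation $\sigma^{\epsilon(\chi)}$ has a nonzero vector fixed by $U(z_0^\perp)$.
\end{lema}

\pf Put $R(z)=\chi(z)^{-1}|z|_E^{-1/2}$. Realize $\chi\rtimes1$ on the smooth functions $\phi$ on the nonzero isotropic vectors that satisfy $\phi(zv)=R(z)\phi(v)$. The group $U(z_0^\perp)$ is transitive on isotropic lines. So its fixed vectors are the multiples of $\phi_0(v)=R((z_0,v))$, and $\phi_0$ lies in one of the two summands.

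Write the upper unipotent elements as $z_{-1}\mapsto z_{-1}+bz_1$, with $b\in\delta F$. For $s\in F^\times$, the character $\psi^E(s\nu b/2)=\psi(s\nu\delta b)$ defines our Whittaker datum if $\omega(s)=1$, and the other datum if $\omega(s)=-1$. Up to scalars, $\chi\rtimes1$ has one Whittaker functional for this character, the Jacquet integral. Each summand is infinite-dimensional, hence generic for some datum. By (L3), the Jacquet integral therefore vanishes on $\sigma^{-\omega(s)}$.

With $y=\nu b/2$, the value of the Jacquet integral on $\phi_0$ is the principal value
$$w(s)=\int_{\delta F}R(1+y)\,\psi^E(sy)\,dy.$$
This is the Fourier transform of a nonzero square-integrable function, so $w(s)\neq0$ for some $s\in F^\times$. For such an $s$, we have $\phi_0\in\sigma^{\omega(s)}$.

For $x,s\in F^\times$, the homogeneity of $R$ gives
$$A(x,s):=\int_{\delta F}R(x+y)\,\psi^E(sy)\,dy=\omega(x)\,w(xs).$$
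The characters $\chi$ and $\chi^{-1}$ are conjugate, so they have the same $L$-factor. Tate's functional equation then says that the Fourier transform of the distribution $R$ on $E$, with respect to $\psi^E$, is $z\mapsto\epsilon(\chi)R(\bar z)$. For $x,x'\in F$ and $y,y'\in\delta F$ we have $\psi^E((x+y)(x'+y'))=\psi^E(xy'+x'y)$. With dual measures on $F$ and $\delta F$, the functional equation becomes the identity of distributions
$$\int_FA(x,x')\,\psi^E(xy')\,dx=\epsilon(\chi)\,R(x'-y')=\epsilon(\chi)\int_FA(x',x)\,\psi^E(xy')\,dx.$$
Hence $A(s,1)=\epsilon(\chi)A(1,s)$, that is, $\omega(s)w(s)=\epsilon(\chi)w(s)$. So $\omega(s)=\epsilon(\chi)$ whenever $w(s)\neq0$. $\blacksquare$

\bigskip
\noindent\textbf{Bibliography}
\medskip

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin: \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504

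[AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann: \emph{Multiplicity one theorems}, Ann. of Math. 172 (2010)

[Ar] J. Arthur: \emph{On local character relations}, Selecta Math. 2 (1996)

[B1] R. Beuzart-Plessis: \emph{La conjecture locale de Gross-Prasad pour les repr\'esentations temp\'er\'ees des groupes unitaires}, M\'em. Soc. Math. Fr. 149 (2016)

[B2] R. Beuzart-Plessis: \emph{Expression d'un facteur epsilon de paire par une formule int\'egrale}, Canad. J. Math. 66 (2014)

[B3] R. Beuzart-Plessis: \emph{Endoscopie et conjecture locale raffin\'ee de Gan-Gross-Prasad pour les groupes unitaires}, Compositio Math. 151 (2015)

[B4] R. Beuzart-Plessis: \emph{A local trace formula for the Gan-Gross-Prasad conjecture for unitary groups: the Archimedean case}, Ast\'erisque 418 (2020). This volume also treats $p$-adic fields.

[BDK] J. Bernstein, P. Deligne, D. Kazhdan: \emph{Trace Paley-Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986)

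[BKV] R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky: \emph{On the depth $r$ Bernstein projector}, Selecta Math. 22 (2016)

[BS] M. Burger, P. Sarnak: \emph{Ramanujan duals II}, Invent. Math. 106 (1991)

[CLR] C. Chen, X. Li, B. Ren: \emph{Local Gan-Gross-Prasad conjecture for unitary groups: trace formula approach for epsilon dichotomy}, arXiv:2610.29483

[CZ] R. Chen, J. Zou: \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, arXiv:2103.07956

[GGP] W. T. Gan, B. Gross, D. Prasad: \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012)

[GGP2] W. T. Gan, B. Gross, D. Prasad: \emph{Restrictions of representations of classical groups: examples}, Ast\'erisque 346 (2012)

[GI] W. T. Gan, A. Ichino: \emph{The Gross-Prasad conjecture and local theta correspondence}, Invent. Math. 206 (2016)

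[GJR] D. Ginzburg, D. Jiang, S. Rallis: \emph{Models for certain residual representations of unitary groups}, Contemp. Math. 488 (2009)

[HD] C. Halleck-Dub\'e: \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750

[HL] M. Harris, J.-S. Li: \emph{A Lefschetz property for subvarieties of Shimura varieties}, J. Algebraic Geom. 7 (1998)

[HT] M. Harris, R. Taylor: \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151 (2001)

[IY] A. Ichino, S. Yamana: \emph{Periods of automorphic forms: the case of $(U_{n+1}\times U_n,U_n)$}, J. reine angew. Math. 746 (2019)

[JPSS] H. Jacquet, I. Piatetski-Shapiro, J. Shalika: \emph{Rankin-Selberg convolutions}, Amer. J. Math. 105 (1983)

[JR] H. Jacquet, S. Rallis: \emph{On the Gross-Prasad conjecture for unitary groups}, Clay Math. Proc. 13 (2011)

[KMSW] T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White: \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731

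[Ko] R. Kottwitz: \emph{Tamagawa numbers}, Ann. of Math. 127 (1988)

[La] J.-P. Labesse: \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press (2011)

[Mo] C. P. Mok: \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015)

[MS] R. Meyer, M. Solleveld: \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. reine angew. Math. 647 (2010)

[MW] C. M{\oe}glin, J.-L. Waldspurger: \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987)

[NV] P. Nelson, A. Venkatesh: \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021)

[P] D. Prasad: \emph{Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007)

[Ro] F. Rodier: \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466 (1975)

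[SV] Y. Sakellaridis, A. Venkatesh: \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017)

[V1] S. Varma: \emph{On a result of M{\oe}glin and Waldspurger in residual characteristic 2}, Math. Z. 277 (2014)

[V2] S. Varma: \emph{Some comments on the stable Bernstein center}, preprint

[W1] J.-L. Waldspurger: \emph{Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997)

[W2] J.-L. Waldspurger: \emph{La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra}, J. Inst. Math. Jussieu 2 (2003)

[W3] J.-L. Waldspurger: \emph{La conjecture locale de Gross-Prasad pour les repr\'esentations temp\'er\'ees des groupes sp\'eciaux orthogonaux}, Ast\'erisque 347 (2012)

[X] H. Xue: \emph{Bessel models for real unitary groups: the tempered case}, Duke Math. J. 172 (2023)

}
\end{document}
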